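\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\mean}[1]{\Big\langle#1\Big\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Complete ionization of molecules by an electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B40, 35B60, 35Q55, 35Q41, 81V55}
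\keywords{Stark effect, ionization, Hartree--Fock equations, Kohn--Sham equations, virial identity, unique continuation}

\begin{abstract}
We prove that a constant electric field, however weak, removes all the electrons from a molecule in the time-dependent Hartree, Hartree--Fock and Kohn--Sham theories. No smallness or symmetry is required of the solution, the self-interaction may be attractive, and the nuclei may perform any bounded motion with bounded velocity. The proof shows that the charge staying near the nuclei exchanges no momentum with infinity on average. This charge then decays exponentially in the direction of the field, and a Carleman estimate forces it to vanish. For repulsive interactions, including the many-body Schr\"odinger equation, we also obtain a polynomial ionization rate whose exponent does not depend on the number of electrons. Both results apply to every time-periodic field with nonzero mean.
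\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F>0$, $\alpha,\theta\in\R$ and $N\geq1$. We study the following system for $u=(u_1,\dots,u_N):[0,\infty)\times\R^3\to\mathbb C^N$:
\begin{align}\label{eq:MF}
i\partial_tu_j=\big(-\Delta-Fx_1+V(t,x)\big)u_j+\alpha\Big(\rho*\frac1{|x|}\Big)u_j-\theta\sum_{k=1}^N\Big(u_j\overline{u_k}*\frac1{|x|}\Big)u_k+g(\rho)u_j .
\end{align}
Here $\rho=|u|^2$, and $g:[0,\infty)\to\R$ is continuous with $|g(\rho)|\leq C\rho^{1/3}$.

System \eqref{eq:MF} describes electrons which feel the potential $V$ of the nuclei, their own mean field, and a uniform force $Fe_1$, where $e_1=(1,0,0)$. It contains the following models.
\begin{enumerate}
\item The Hartree equation ($\alpha=1$, $\theta=0$, $g=0$) and the Hartree--Fock equations ($\alpha=\theta=1$, $g=0$).
\item The Kohn--Sham equations in the adiabatic local density approximation ($\alpha=1$, $\theta=0$), for instance with the Dirac--Slater exchange term $g(\rho)=-c\rho^{1/3}$.
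\item Self-attracting models, such as the Schr\"odinger--Newton equation ($\alpha=-1$, $\theta=0$, $g=0$) and the focusing Schr\"odinger equation with nonlinearity $-|u|^{2/3}u$.
\end{enumerate}
The nuclei are allowed to move, and we allow an additional localized forcing.

\begin{assum}\label{assumV}
There is $A\geq1$ such that
\[
V(t,x)=-\sum_{m=1}^{m_0}\frac{Z_m}{|x-q_m(t)|}+V_0(t,x),
\]
where $Z_m\in\R$, the curves $q_m$ and the real function $V_0$ are $C^1$, and
\[
|q_m|+|\dot q_m|\leq A,\qquad V_0^2+|\nabla_{t,x}V_0|\leq A(1+|x|)^{-2}.
\]
\end{assum}

By a \emph{solution} we mean a nonzero solution in $C^0([0,\infty),\mc D)\cap C^1([0,\infty),L^2)$, where $\mc D=\{f\in H^2:\ |x|f\in L^2\}$.

We ask whether any part of the charge can stay near the nuclei forever. In classical mechanics it can, when $F$ is small. In quantum mechanics one expects, following Oppenheimer \cite{Opp28}, that all the charge tunnels out. For linear time-independent Hamiltonians this is a spectral statement, and it is known. For \eqref{eq:MF} there is no spectral theory to appeal to. The effective potential depends on time in an unknown way, it deepens as the screening charge leaves, and an attractive self-interaction can bind the charge by itself. To our knowledge, the question was open for large data in each of the models above.

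\subsection{Main results}

\subsubsection{Complete ionization in mean-field theories}
Our first result says that all the charge ends up in free fall.

\begin{theorem}\label{thm:MF}
Let $F>0$ and let $V$ satisfy Assumption~\ref{assumV}. Every solution of \eqref{eq:MF} satisfies, as $t\to+\infty$,
\begin{align}\label{eq:fall}
\norm{(-i\nabla-Fte_1)u(t)}_{L^2}=o(t),\qquad \norm{(x-Ft^2e_1)u(t)}_{L^2}=o(t^2).
\end{align}
In particular, $\int_{\{x_1\leq Ft^2/2\}}\rho(t,x)\,dx\to0$.
\end{theorem}

Thus \eqref{eq:MF} has no standing waves and no periodic or almost periodic solutions. Note that \eqref{eq:fall} holds as a true limit, with no averaging in time.

The linear one-body theory is due to Avron and Herbst \cite{AH77}, among others. For many-electron systems, the absence of bound states was studied by Sigal \cite{Sig89}, and the spectral and scattering theory was developed by Herbst, M\o ller and Skibsted \cite{HMS95,HMS96}. When $V=0$, the Avron--Herbst transformation removes the field from the nonlinear equation as well; see Carles and Nakamura \cite{CN04}.

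In the presence of nuclei, the closest nonlinear result we know is that of Lenzmann and Lewin \cite{LL13}. For a Hartree atom without a field, they bound the time-averaged charge in any ball by a multiple of the nuclear charge. For small solutions of the Kohn--Sham equations without a field, we refer to Pusateri and Sigal \cite{PS21}.

\subsubsection{A rate for repulsive interactions}
Our second result also covers the many-body Schr\"odinger equation on $\R^{3N}$,
\begin{align}\label{eq:MB}
i\partial_tU=\sum_{j=1}^N\big(-\Delta_{x^j}-Fx^j_1+V(t,x^j)\big)U+\sum_{j<k}\frac{U}{|x^j-x^k|}.
\end{align}
No symmetry is imposed on $U$. In this case we write $u=(u_1,\dots,u_N)$, where $u_j(t,x)\in L^2(\R^{3N-3})$ is $U(t)$ evaluated at $x^j=x$. Then $u$ is again a function on $\R^3$ with values in a Hilbert space, and $\rho=|u|^2$ is the one-body density.

\begin{theorem}\label{thm:rate}
Let $F>0$ and let $V$ satisfy Assumption~\ref{assumV}. There is $\delta_0>0$, depending only on $F$ and $V$, with the following property. For every $N$ and every solution of \eqref{eq:MB}, or of \eqref{eq:MF} with $g=0$ and $\alpha\geq\theta\geq0$, there is $C>0$ such that for $t\geq1$
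\[
\norm{(-i\nabla-Fte_1)u(t)}_{L^2}\leq Ct^{1-\delta_0},\qquad \norm{(x-Ft^2e_1)u(t)}_{L^2}\leq Ct^{2-\delta_0}.
\]
In particular, $\int_{\{x_1\leq Ft^2/2\}}\rho(t,x)\,dx\leq Ct^{-2\delta_0}$.
\end{theorem}

\subsubsection{Time-dependent fields}
Since the nuclei may move, an oscillating field of any amplitude can be added.

\begin{corollary}\label{cor:AC}
Theorems~\ref{thm:MF} and~\ref{thm:rate} remain true if the force $Fe_1$ in the equations is replaced by $Fe_1+\frac12\ddot c(t)$, where $c\in C^2([0,\infty),\R^3)$ and $c,\dot c$ are bounded. Up to a rotation, this includes every continuous time-periodic field with nonzero mean.
\end{corollary}

For linear equations in periodic fields with nonzero mean, the absence of bound states and asymptotic completeness were studied by M\o ller \cite{Mol00}, Adachi \cite{Ada07}, and Adachi, Kimura and Shimizu \cite{AKS10}. Those works describe the scattering more precisely than we do. Corollary~\ref{cor:AC} needs no periodicity and allows Coulomb singularities, any number of electrons, and nonlinear models.

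\subsubsection{Related methods and further comments}

\paragraph{\textit{On the proofs}}
We use the fact that a repulsive pair interaction has a favorable sign in virial identities with convex weights, as in \cite{LL13}. Proving exponential decay first and then increasing the rate to reach a contradiction is the scheme of Froese and Herbst \cite{FH82} for eigenfunctions. Convexity in time of exponentially weighted norms was used for unique continuation by Escauriaza, Kenig, Ponce and Vega \cite{EKPV08}.

The additional difficulty here is that the kinetic energy grows like $t^2$. The bound charge could therefore, a priori, hold itself against the field by ejecting less and less matter at higher and higher speed. We exclude this by showing that the square root of the downstream first moment of $\rho$ is almost convex in time.

\paragraph{\textit{What is not covered}}
The exponent $\delta_0$ is very small and we do not claim that it is optimal. We obtain no rate in Theorem~\ref{thm:MF}. The proofs use $F\neq0$ in an essential way, so they say nothing about fields with zero mean. For one-body results on ionization by periodic forcing, see Costin, Lebowitz and Tanveer \cite{CLT10}.

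\subsection{Outline of the article}
Section~\ref{sec:pre} collects the virial identities and a smoothing estimate. In Section~\ref{sec:mean} we prove ionization in a time-averaged sense, and in Section~\ref{sec:fall} we deduce Theorem~\ref{thm:MF}. Theorem~\ref{thm:rate} and Corollary~\ref{cor:AC} are proved in Section~\ref{sec:rate}. Appendix~\ref{app} contains an algebraic identity used there.

\section{Preliminaries}\label{sec:pre}

\subsection{Functional setting and virial identities}
We write $\norm{\cdot}$ for the $L^2(\R^3)$ norm, and integrals without a domain are over $\R^3$. Put $q_0=0$ and $w(t,x)=C_0\sum_{m=0}^{m_0}|x-q_m(t)|^{-2}$. For $C_0$ large,
\begin{align}\label{eq:w}
V^2+|\nabla V|+|\partial_tV|\leq w,\qquad w\leq C|x|^{-2}\ \text{ for }|x|\geq2A.
\end{align}

For \eqref{eq:MF} we set $G(\rho)=\int_0^\rho g$ and
\[
\rho_2(x,y)=\alpha\rho(x)\rho(y)-\theta\,|u(x)\cdot\overline{u(y)}|^2 .
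\]
For \eqref{eq:MB} we set $g=G=0$, and $\rho_2$ is the sum over $j\neq k$ of the marginals of $|U|^2$ in the variables $(x^j,x^k)$. Under the hypotheses of Theorem~\ref{thm:rate} we have $\rho_2\geq0$. In all cases we define
\[
M=\int\rho,\qquad K=\norm{\nabla u}^2,\qquad X=\int x_1\rho,
\]
\[
E=K-FX+\int V\rho+\frac12\iint\frac{\rho_2(x,y)}{|x-y|}+\int G(\rho).
\]

\begin{lemma}\label{lem:virial}
The mass $M$ is constant and $\dot E=\int\partial_tV\,\rho$. Let $\Phi$ be a real smooth function whose derivatives of orders $1$ to $4$ are bounded. Then $I=\int\Phi\rho$ is $C^2$ in time, $\dot I=2\im\int\overline u\cdot(\nabla\Phi\cdot\nabla u)$, and
\begin{align}\label{eq:virial}
\ddot I=\mc Q_\Phi(u)+\iint\big(\nabla\Phi(x)-\nabla\Phi(y)\big)\cdot\frac{x-y}{|x-y|^3}\,\rho_2+2\int\Delta\Phi\,\big(\rho g(\rho)-G(\rho)\big),
\end{align}
where
\[
\mc Q_\Phi(u)=\int4\nabla^2\Phi(\nabla u,\nabla\overline u)+\big(2F\partial_1\Phi-2\nabla\Phi\cdot\nabla V-\Delta^2\Phi\big)\rho.
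\]
\end{lemma}

\begin{proof}
Write \eqref{eq:MF} as $i\partial_tu=(H_0+\mc W)u$, where $H_0=-\Delta-Fx_1$ and $\mc W$ is the Hermitian matrix
\[
\mc W=\big(V+\alpha\rho*|x|^{-1}+g(\rho)\big)\mathrm{Id}-\theta\,(uu^*)*|x|^{-1}.
\]
By Hardy's inequality, every term of the equation is continuous in time with values in $L^2$. Since $\mc W$ is Hermitian, $\partial_t\rho=-2\dv\im(\overline u\cdot\nabla u)$, which gives the statements on $M$ and $\dot I$. Pairing the equation with $\partial_tu$ gives $\dot E$.

The operator $\mc B=2\nabla\Phi\cdot\nabla+\Delta\Phi$ is skew-symmetric, and therefore
\begin{align}\label{eq:virial0}
\ddot I=2\re\int\overline{(H_0+\mc W)u}\cdot\mc Bu.
\end{align}
The part containing $\mc W$ equals $2\int\operatorname{tr}\big(\mc W\dv(\nabla\Phi\,uu^*)\big)$. We integrate by parts and symmetrize the double integral in $x$ and $y$ to obtain \eqref{eq:virial}. For \eqref{eq:MB}, the same computation is performed on $\R^{3N}$ with the weight $\sum_j\Phi(x^j)$.
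\end{proof}

Expanding the square, and using the continuity equation, we also have
\begin{align}\label{eq:reduction}
\begin{aligned}
\norm{(-i\nabla-Fte_1)u}^2&=K-Ft\dot X+F^2Mt^2,\\
\tfrac{d}{dt}\norm{(x-Ft^2e_1)u}&\leq2\norm{(-i\nabla-Fte_1)u}.
\end{aligned}
\end{align}
In both theorems it is thus enough to bound $K-Ft\dot X+F^2Mt^2$ from above.

\begin{remark}
Our results are a priori statements, and no existence theorem enters their proofs. For the Cauchy problem with moving nuclei and external fields, we refer to Canc\`es and Le Bris \cite{CL99} in the Hartree--Fock case and to Yajima \cite{Yaj16} in the many-body case. For $H^2$ solutions with a local nonlinearity of class $C^1$, see Kato \cite{Kat87}.
\end{remark}

\subsection{A smoothing estimate}
From now until the end of Section~\ref{sec:fall}, $u$ is a fixed solution of \eqref{eq:MF}. Constants may depend on $u$ and on the equation. Dependence on other parameters is indicated by subscripts. A \emph{unit interval} is an interval $J=[j,j+1]$ with $j\geq0$ an integer.

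Set
\[
W=\sqrt w+\rho*|x|^{-1}+\rho^{1/3}.
\]
Then $|\mc W|\leq CW$. By conservation of mass, $W(t)$ is bounded in the Lorentz space $L^{3,\infty}$. H\"older's inequality in Lorentz spaces gives
\begin{align}\label{eq:holder}
\norm{Wv}\leq C\norm{W}_{L^{3,\infty}}\norm{v}_{L^{6,2}}\leq C\norm{v}_{L^{6,2}}.
\end{align}

We use two published facts. The first is the endpoint Strichartz estimate in its Lorentz form \cite[Theorem 10.1]{KT98},
\[
\norm{e^{it\Delta}f}_{L^2(\R,L^{6,2}(\R^3))}\leq C\norm f.
\]
The second is the Avron--Herbst formula \cite{AH77}, which implies $|e^{-itH_0}f|(x)=|e^{it\Delta}f|(x-Ft^2e_1)$. Hence $e^{-itH_0}$ obeys the same estimate.

\begin{lemma}\label{lem:smooth}
There are $C$ and $n_0$ with the following property. Let $\omega(x_1)$ be smooth and bounded together with its first two derivatives, let $\lambda\in\R$, and put
\[
v=\omega u,\qquad f=2\omega'\partial_1u+\omega''u-\lambda v.
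\]
For every unit interval $J$ and every $\tau=1/n$ with $n\geq n_0$ an integer,
\[
\int_J\norm v_{L^{6,2}}^2dt\leq\frac C\tau\int_J\norm v^2dt+C\tau\int_J\norm f^2dt.
\]
\end{lemma}

\begin{proof}
We have $i\partial_tv=(H_0+\lambda)v+\mc Wv+f$. Let $J'$ be an interval of length $\tau$. We apply Duhamel's formula from a time at which $\norm v$ is minimal on $J'$. The Strichartz estimate and Minkowski's inequality give
\[
\int_{J'}\norm v_{L^{6,2}}^2\leq\frac C\tau\int_{J'}\norm v^2+C\tau\int_{J'}\big(\norm{\mc Wv}^2+\norm f^2\big).
\]
The left-hand side is finite because $H^1\subset L^{6,2}$. For small $\tau$, the term $\mc Wv$ is absorbed by \eqref{eq:holder}. We then sum over $n$ such intervals.
\end{proof}

Taking $\omega=1$ and $\lambda=0$, we get for every unit interval
\begin{align}\label{eq:unit}
\int_J\int(1+W^2)\rho\,dx\,dt\leq C.
\end{align}

\subsection{Momentum in the direction of the field}
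For a smooth function $\Psi(x_1)$, bounded together with three derivatives, let $P_\Psi=2\im\int\Psi\,\overline u\cdot\partial_1u$. Lemma~\ref{lem:virial} with $\Phi'=\Psi$ reads
\begin{align}\label{eq:P}
\dot P_\Psi=\int4\Psi'|\partial_1u|^2+(2F\Psi-\Psi''')\rho+\mc F_\Psi.
\end{align}
By \eqref{eq:virial0} and \eqref{eq:virial} respectively, the force term satisfies
\begin{align}
\mc F_\Psi&=2\re\int\overline{\mc Wu}\cdot(2\Psi\partial_1u+\Psi'u),\label{eq:F1}\\
|\mc F_\Psi|&\leq2\int|\Psi|w\rho+C\int|\Psi'|W\rho+C\iint\frac{|\Psi(x_1)-\Psi(y_1)|}{|x-y|^2}\rho(x)\rho(y).\label{eq:F2}
\end{align}
The last two terms in \eqref{eq:F2} are at most $C\norm{\Psi'}_{L^\infty}\int W\rho$. We write $\sigma=\rho+|\partial_1u|^2$.

\begin{lemma}\label{lem:apriori}
For all $t\geq0$,
\begin{gather}
K+\int|x_1|\rho\leq C(1+t)^2,\qquad K\leq FX+C(1+t),\label{eq:K}\\
\int_0^t\int\frac{\sigma}{1+x_1^2}\,dx\,ds\leq C(1+t).\label{eq:local}
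\end{gather}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:virial} gives
\begin{align}\label{eq:X}
|\ddot X-2FM|\leq2\int w\rho,\qquad|\dot E|\leq\int w\rho.
\end{align}
By \eqref{eq:unit}, $|X|\leq C(1+t)^2$ and $|E|\leq C(1+t)$. The last three terms in the definition of $E$ are bounded by $C\int W\rho\leq C\sqrt K$. Hence $K\leq FX+C(1+t)+C\sqrt K$, and both bounds on $K$ follow.

The time derivative of $\int(1+x_1^2)^{1/2}\rho$ is at most $2\sqrt{MK}$, which completes the proof of \eqref{eq:K}. For \eqref{eq:local}, integrate \eqref{eq:P} with $\Psi=\arctan$, and use $|P_\Psi|\leq C\sqrt K$, \eqref{eq:F2} and \eqref{eq:unit}.
\end{proof}

\section{Ionization on average}\label{sec:mean}

\subsection{The momentum flux at infinity}
Fix a smooth function $\psi_0$ with $\psi_0=0$ on $(-\infty,1]$, $\psi_0'>0$ on $(1,4)$ and $\psi_0=1$ on $[4,\infty)$. For $L\geq2A$ let
\[
\Psi_L(x_1)=\psi_0(x_1/L),\qquad\Phi_L(x_1)=\int_0^{x_1}\Psi_L .
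\]
Thus $\max(0,x_1-4L)\leq\Phi_L\leq|x_1|$. For $t\geq1$ define
\[
I_L=\int\Phi_L\rho,\qquad\mu_L=\int\Psi_L^2\rho,\qquad y_L=\big(FI_L+F^2t^2\big)^{1/2}.
\]
By \eqref{eq:K}, we have $Ft\leq y_L\leq Ct$ and
\begin{align}\label{eq:Ky}
K+F^2t^2\leq y_L^2+C_Lt.
\end{align}

\begin{lemma}\label{lem:flux}
For $t\geq1$,
\begin{align}\label{eq:slope}
\dot y_L^2\leq F^2(\mu_L+1)+C_L/t.
\end{align}
Moreover, there are $c,C>0$ independent of $L$ such that, for $1\leq t_1\leq t_2$,
\begin{align}\label{eq:convex}
\dot y_L(t_2)-\dot y_L(t_1)\geq c\int_{t_1}^{t_2}\int\Psi_L'|\partial_1u|^2dx\,\frac{dt}t-\frac CL\Big(1+\log\frac{t_2}{t_1}\Big)-\frac{C_L}{t_1}.
\end{align}
\end{lemma}

\begin{proof}
Since $|\dot I_L|\leq2\sqrt{\mu_LK}$, the Cauchy--Schwarz inequality gives
\[
|y_L\dot y_L|\leq F\big(\sqrt{\mu_LK}+Ft\big)\leq F\sqrt{\mu_L+1}\,\sqrt{K+F^2t^2}.
\]
Together with \eqref{eq:Ky}, this proves \eqref{eq:slope}. Consequently,
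\[
y_L\ddot y_L=\frac F2\ddot I_L+F^2-\dot y_L^2\geq\frac F2\big(\dot P_{\Psi_L}-2F\mu_L\big)-\frac{C_L}t.
\]
We have $\Psi_L\geq\Psi_L^2$ and $\Psi_Lw+|\Psi_L'|+|\Psi_L'''|\leq C/L$. By \eqref{eq:P} and \eqref{eq:F2},
\[
\dot P_{\Psi_L}-2F\mu_L\geq4\int\Psi_L'|\partial_1u|^2-\frac CL\int(1+W)\rho.
\]
We divide by $y_L$, integrate in time, and use $Ft\leq y_L\leq Ct$ and \eqref{eq:unit}.
\end{proof}

\subsection{Logarithmic means}
Let $a_n<b_n$ be any integers with $a_n\to\infty$ and $b_n/a_n\to\infty$. Define
\[
\langle f\rangle=\lim_n\frac1{\log(b_n/a_n)}\int_{a_n}^{b_n}f(t)\,\frac{dt}t,
\]
where the limit is taken along a fixed free ultrafilter. This mean is positive, and it is linear on functions with $\langle|f|\rangle<\infty$. If $\int_0^t|f|\leq C(1+t)$, then $\langle|f|\rangle<\infty$ by a dyadic decomposition. Hence, by \eqref{eq:unit} and \eqref{eq:local}, all the means written below are finite. We put
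\[
m_j=\mean{\int_{\{j\leq x_1\leq j+1\}}\sigma},\qquad j\in\mathbb Z.
\]

\begin{lemma}\label{lem:mean}
The following properties hold.
\begin{enumerate}
\item If $f,h\geq0$ and $\int_Jf\leq\int_Jh$ for every unit interval $J$, then $\langle f\rangle\leq\langle h\rangle$.
\item If $\omega(x_1)\geq0$ is bounded and decays exponentially, then $\langle\int\omega\sigma\rangle\leq\sum_jm_j\sup_{[j,j+1]}\omega$.
\item If $\Psi$ and its first three derivatives decay exponentially, then $\langle\dot P_\Psi\rangle=0$.
\item Let $\veps>0$ and $f\geq0$ with $\int_0^tf=O(1+t)$. Then $\langle\int_0^\infty e^{-\veps|t-s|}f(s)\,ds\rangle\leq C_\veps\langle f\rangle$, with $C_\veps$ independent of $f$.
\item $\sum_{j=0}^nm_j\leq C\log(2+n)$ for all $n\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a unit interval contained in $[a_n,b_n]$, the function $1/t$ varies by a factor at most $1+1/a_n$.

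(2) By \eqref{eq:local}, the region $|x_1|\geq n$ contributes at most $C\sup_{|x_1|\geq n}(1+x_1^2)\omega$. This tends to $0$ as $n\to\infty$.

(3) We have $\int_a^b\dot P_\Psi\,t^{-1}dt=[P_\Psi/t]_a^b+\int_a^bP_\Psi\,t^{-2}dt$. The first term is bounded by \eqref{eq:K}. The second is bounded by \eqref{eq:local}, because $|P_\Psi|\leq\int|\Psi|\sigma$.

(4) Since $(1+s)/t\leq2+|t-s|$ for $t\geq1$,
\[
\int_a^be^{-\veps|t-s|}\,\frac{dt}t\leq\frac{C_\veps}{1+s}\,e^{-\veps\operatorname{dist}(s,[a,b])/2}.
\]
The integrals of $f/(1+s)$ over unit intervals are bounded. So the values $s\notin[a_n,b_n]$ contribute $O(1)$, which disappears after division by $\log(b_n/a_n)$.

(5) The function $\dot y_L$ is bounded by \eqref{eq:slope}, so \eqref{eq:convex} gives $\langle\int\Psi_L'|\partial_1u|^2\rangle\leq C/L$. Since $\Psi_L'\geq c/L$ on $[2L,3L]$, we get $\sum_{2L\leq j<3L}m_j\leq C$ for all integers $L\geq2A$. Summing over a geometric progression of values of $L$ proves the claim.
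\end{proof}

\subsection{Exponential decay}
For $0<\kappa\leq1$, $0<\delta\leq1$ and $L\geq1$, consider the weight
\begin{align}\label{eq:Phi}
\Phi(x_1)=\frac{e^{\kappa x_1}}{(1+z)^{1+\delta}},\qquad z=e^{\kappa(x_1-L)},\qquad\text{so that}\quad\Phi'=\kappa\Phi\,\frac{1-\delta z}{1+z}.
\end{align}
It decays exponentially at both ends. It satisfies $|\Phi'|\leq\kappa\Phi$, and $|\Phi^{(j)}|\leq C\kappa^j\Phi$ for $j\leq4$ with an absolute constant.

\begin{lemma}\label{lem:slow}
There are $\kappa_0\in(0,\min(1,2/F)]$ and $C$, independent of $\delta$ and $L$, such that the following holds for $\kappa=\kappa_0$. If $\Psi=\Phi$ or $\Psi=\Phi'/\kappa_0$, then
\[
\dot P_\Psi\geq\int\big(4\Psi'|\partial_1u|^2+2F\Psi\rho\big)-\mc R(t),
\]
where $\mc R\geq0$ and, for every unit interval $J$,
\begin{align}\label{eq:R}
\int_J\mc R\,dt\leq C+\int_J\int\Big(\frac F6\Phi\rho+\frac12|\Phi'||\partial_1u|^2\Big)dx\,dt.
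\end{align}
\end{lemma}

\begin{proof}
In both cases $|\Psi|\leq\Phi$ and $|\Psi'|+|\Psi'''|\leq C\kappa\Phi$. Treating $\kappa|x_1-y_1|\leq1$ and $\kappa|x_1-y_1|\geq1$ separately, we find
\[
|\Psi(x_1)-\Psi(y_1)|\leq C\kappa|x_1-y_1|\big(\Phi(x_1)+\Phi(y_1)\big).
\]
By \eqref{eq:P} and \eqref{eq:F2}, we may therefore take $\mc R=\int\Phi\,(C\kappa(1+W)+2w)\rho$.

Outside a fixed ball, $2w\leq F/12$. Inside that ball $\Phi\leq C$, so its contribution to $\int_J\int\Phi w\rho$ is bounded by \eqref{eq:unit}. Finally, \eqref{eq:holder} and Lemma~\ref{lem:smooth}, with $\omega=\sqrt\Phi$, $\lambda=0$ and $\tau=1/n_0$, give
\[
\int_J\int\Phi(1+W)\rho\leq C\int_J\int\big(\Phi\rho+|\Phi'||\partial_1u|^2\big).
\]
This proves \eqref{eq:R} when $\kappa$ is small.
\end{proof}

We fix $\kappa=\kappa_0$ in \eqref{eq:Phi}. The next result gives exponential decay first on average, and then at all times outside a set of mean zero. The second form is what makes the nonlinear potential small downstream.

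\begin{proposition}\label{prop:decay}
We have $\sum_{j\geq0}e^{\kappa_0j}m_j<\infty$. Moreover, there is $C_*$ with the following property. For $L'\geq1$, let $\mc T_{L'}$ be the union of the unit intervals $J$ such that
\[
\sup_{t\in J}\int_{\{x_1\leq L'\}}e^{\kappa_0x_1}\rho(t,x)\,dx>C_*.
\]
Then $\langle\mathbf 1_{\mc T_{L'}}\rangle=0$ for every $L'$.
\end{proposition}

\begin{proof}
\emph{Step 1. Decay on average.}
Take $\Psi=\Phi$ with $\delta\leq1/2$. Lemma~\ref{lem:slow} and Lemma~\ref{lem:mean}(1),(3) give
\[
\mean{\int3(\Phi')_+|\partial_1u|^2+F\Phi\rho}\leq C+5\mean{\int(\Phi')_-|\partial_1u|^2}.
\]
By \eqref{eq:Phi}, $(\Phi')_-\leq C_L\,\delta e^{-\kappa_0\delta x_1}\mathbf 1_{\{x_1\geq0\}}$. By Lemma~\ref{lem:mean}(2),(5), the last mean is at most $C_L\delta\log(1/\delta)$. On $\{x_1\leq L\}$ we have $\Phi\geq e^{\kappa_0x_1}/4$ and $\Phi'\geq\kappa_0\Phi/4$. Letting $\delta\to0$, we obtain
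\[
\mean{\int_{\{x_1\leq L\}}e^{\kappa_0x_1}\sigma}\leq C
\]
with $C$ independent of $L$. This proves the first claim.

\smallskip
\emph{Step 2. A maximum principle in time.}
Now take $\delta=1$, $\Psi=\Phi'/\kappa_0$ and $I=\int\Phi\rho$. Then
\[
\Psi=\Phi\,\frac{1-z}{1+z},\qquad\Psi'=\kappa_0\Phi\,\frac{1-4z+z^2}{(1+z)^2}.
\]
In particular $\Psi\geq\Phi/2$ and $\Psi'\geq\kappa_0\Phi/2$ for $x_1\leq L-3/\kappa_0$. Set
\[
r_L(t)=\int_{\{x_1\geq L-3/\kappa_0\}}\Phi\sigma.
\]
By Step 1 and Lemma~\ref{lem:mean}(2), $\langle r_L\rangle\to0$ as $L\to\infty$. Lemma~\ref{lem:slow} gives
\[
\kappa_0^{-1}\ddot I\geq\int\Phi\big(2\kappa_0|\partial_1u|^2+F\rho\big)-\mc R-Cr_L.
\]

Let $\veps=(\kappa_0F/2)^{1/2}\leq1$, $t_0>0$ and $\zeta(t)=e^{-\veps|t-t_0|}$. On a unit interval, $\zeta$ varies by a factor less than $3$. Hence \eqref{eq:R} and $|\Phi'|\leq\kappa_0\Phi$ yield
\[
\int_0^\infty\zeta\ddot I\,dt\geq\veps^2\int_0^\infty\zeta I\,dt-C-C\int_0^\infty\zeta r_L\,dt.
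\]
The function $I$ is bounded and $\dot I=O(t)$. After two integrations by parts, the left-hand side equals $\veps^2\int_0^\infty\zeta I-2\veps I(t_0)$, up to a boundary term at $t=0$ of size at most $C_Le^{-\veps t_0}$. Therefore
\begin{align}\label{eq:max}
I(t_0)\leq C_1+C_1\int_0^\infty e^{-\veps|t_0-s|}r_L(s)\,ds+C_Le^{-\veps t_0},
\end{align}
with $C_1$ independent of $L$ and $t_0$.

Put $C_*=4(C_1+1)$ and let $L\geq L'$. Then $\int_{\{x_1\leq L'\}}e^{\kappa_0x_1}\rho\leq4I$. So each $t\in\mc T_{L'}$ lies within distance $1$ of a time $t_0$ with $I(t_0)>C_1+1$. By \eqref{eq:max},
\[
\mathbf 1_{\mc T_{L'}}(t)\leq3C_1\int_0^\infty e^{-\veps|t-s|}r_L(s)\,ds+3C_Le^{-\veps t}.
\]
Lemma~\ref{lem:mean}(4), which applies thanks to \eqref{eq:local}, gives $\langle\mathbf 1_{\mc T_{L'}}\rangle\leq C\langle r_L\rangle$. We conclude by letting $L\to\infty$.
\end{proof}

\subsection{Unique continuation from infinity}
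We now use a weight which is steep enough near the nuclei to absorb the whole potential.

\begin{proposition}\label{prop:UCP}
For every choice of the windows $[a_n,b_n]$, we have $\langle\int w\rho\rangle=0$.
\end{proposition}

\begin{proof}
\emph{Step 1. A Carleman inequality.}
We use three parameters $k\geq1$, $R\geq2A$ and $L\geq3R$, chosen in this order. Let $\kappa(x_1)$ be a smooth nonincreasing function with
\[
\kappa=k\ \text{ on }(-\infty,2R],\qquad\kappa=\kappa_0\ \text{ on }[3R,L],\qquad\kappa=-\kappa_0\ \text{ on }[L+1,\infty).
\]
We require $|\kappa'|+|\kappa''|\leq Ck/R$ on $[2R,3R]$ and $|\kappa'|+|\kappa''|\leq C$ on $[L,L+1]$. Set
\[
\Psi=\exp\int_0^{x_1}\kappa,\qquad v=\sqrt\Psi\,u,\qquad\widetilde\kappa=\max(\kappa,\kappa_0).
\]
We have $\sqrt\Psi\,\partial_1u=\partial_1v-\frac\kappa2v$ and $\Psi'''=(\kappa^3+3\kappa\kappa'+\kappa'')\Psi$. After an integration by parts, \eqref{eq:P} and \eqref{eq:F1} become
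\[
\dot P_\Psi=\int4\kappa|\partial_1v|^2+(2F+\kappa\kappa'-\kappa'')|v|^2+4\re\int\overline{\mc Wv}\cdot\partial_1v.
\]

Take $R$ so large that $|\kappa\kappa'-\kappa''|\leq F$ on $\{x_1\leq L\}$. We bound the last integrand by $\widetilde\kappa|\partial_1v|^2+C\widetilde\kappa^{-1}W^2|v|^2$. Since $\langle\dot P_\Psi\rangle=0$, we obtain
\begin{align}\label{eq:carleman}
\begin{aligned}
\mc N&:=\mean{\int3\widetilde\kappa|\partial_1v|^2+F|v|^2}\\
&\leq\frac Ck\mean{\int_{\{x_1\leq R\}}W^2|v|^2}+C\mean{\int_{\{x_1\geq R\}}W^2|v|^2}+C\mean{\int_{\{x_1\geq L\}}\Psi\sigma}.
\end{aligned}
\end{align}
For $x_1\geq0$ we have $\Psi\leq C_{k,R}e^{\kappa_0x_1}$. By Proposition~\ref{prop:decay} and Lemma~\ref{lem:mean}(2), the last term tends to $0$ as $L\to\infty$, for fixed $k$ and $R$.

\smallskip
\emph{Step 2. The region containing the nuclei.}
Let $\chi(x_1)$ be a smooth cutoff equal to $1$ for $x_1\leq R$ and to $0$ for $x_1\geq2R$, with uniformly bounded derivatives. We apply Lemma~\ref{lem:smooth} with $\omega=\chi e^{kx_1/2}$ and $\lambda=-k^2/4$. Then $\omega u=\chi v$, and a direct computation gives
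\[
f=(k\chi+2\chi')\partial_1v+\chi''v.
\]
Since $\widetilde\kappa=k$ on the support of $\chi$, \eqref{eq:holder} and Lemma~\ref{lem:mean}(1) yield
\[
\frac Ck\mean{\int_{\{x_1\leq R\}}W^2|v|^2}\leq\frac Ck\big\langle\norm{\chi v}_{L^{6,2}}^2\big\rangle\leq C\Big(\frac1{k\tau}+\tau\Big)\mc N.
\]
We fix $\tau$ small, and then $k$ large, so that the right-hand side is at most $\mc N/3$.

\smallskip
\emph{Step 3. The downstream region.}
Lemma~\ref{lem:smooth} with $\omega=\sqrt\Psi$ and $\lambda=0$ gives
\begin{align}\label{eq:v62}
\big\langle\norm v_{L^{6,2}}^2\big\rangle\leq C_k\,\mc N,
\end{align}
with $C_k$ independent of $R$ and $L$.

Let $L'\geq2R$ and $t\notin\mc T_{L'}$. The density $\rho_1=\rho\,\mathbf 1_{\{R/2\leq x_1\leq L'\}}$ has mass at most $C_*e^{-\kappa_0R/2}$. On $\{R\leq x_1\leq L'-R\}$ we have
\[
W\leq\frac CR+W_1,\qquad W_1=\rho_1*|x|^{-1}+\rho_1^{1/3},\qquad\norm{W_1}_{L^{3,\infty}}\leq Ce^{-\kappa_0R/6}.
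\]
Two contributions remain. The times in $\mc T_{L'}$ contribute nothing to the mean, by \eqref{eq:unit} and Proposition~\ref{prop:decay}, because $\Psi$ is bounded. By \eqref{eq:unit} again, the region $\{x_1\geq L'-R\}$ contributes at most $C\sup_{x_1\geq L'-R}\Psi$, which tends to $0$ as $L'\to\infty$. Using \eqref{eq:v62}, we deduce
\[
C\mean{\int_{\{x_1\geq R\}}W^2|v|^2}\leq C_k\big(R^{-2}+e^{-\kappa_0R/3}\big)\mc N\leq\frac{\mc N}3
\]
for all large $R$.

\smallskip
\emph{Step 4. Conclusion.}
Since $\mc N$ is finite, \eqref{eq:carleman} now shows that $\mc N\to0$ as $L\to\infty$, for each large $R$. On $\{|x|\leq R\}$ we have $\Psi\geq e^{-kR}$. By \eqref{eq:holder} and \eqref{eq:v62}, it follows that $\langle\int_{\{|x|\leq R\}}w\rho\rangle=0$. Finally $\int_{\{|x|\geq R\}}w\rho\leq CR^{-2}$ by \eqref{eq:w}, and we let $R\to\infty$.
\end{proof}

\section{Convergence to free fall}\label{sec:fall}

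Proposition~\ref{prop:UCP} provides times at which the charge is almost in free fall. Lemma~\ref{lem:flux} allows us to fill the gaps between these times.

\begin{proof}[Proof of Theorem~\ref{thm:MF}]
\emph{Step 1. Good times.}
Let $f=\int w\rho$ and $\overline f(t)=t^{-1}\int_0^tf$. By \eqref{eq:unit}, $\overline f$ is bounded for $t\geq1$. Since $(f-\overline f)/t$ is the derivative of $\overline f$, Proposition~\ref{prop:UCP} gives $\langle\overline f\rangle=\langle f\rangle=0$ for every choice of windows.

Fix a small $\eta>0$. We claim that there is $\Lambda>1$ such that, for all large $T$, the interval $[T/\Lambda,T]$ contains a time $t_1$ with $\overline f(t_1)\leq\eta$. Otherwise there would be windows $[a_n,b_n]$, with $a_n\to\infty$ and $b_n/a_n\to\infty$, on which $\overline f>\eta$.

Fix $L\geq2A$ with $(1+\log2\Lambda)/L\leq\eta$, and put $v_*=F\sqrt{M+1}$. In the rest of the proof, $C$ is independent of $\eta$, and $T$ is large depending on $\eta$, $\Lambda$ and $L$.

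\smallskip
\emph{Step 2. The slope of $y_L$ is almost maximal.}
By \eqref{eq:slope} and \eqref{eq:Ky},
\begin{align}\label{eq:upper}
y_L(t)\leq v_*t+o(t),\qquad K(t)\leq F^2Mt^2+o(t^2).
\end{align}
Integrating \eqref{eq:X} twice gives $X(t_1)\geq(FM-3\eta)t_1^2$. Since $I_L\geq X-4LM$, we get $y_L(t_1)\geq(v_*-C\eta)t_1$. Comparing with \eqref{eq:upper} at time $t_1/2$, we find $t_2\in[t_1/2,t_1]$ such that $\dot y_L(t_2)\geq v_*-C\eta$.

By \eqref{eq:convex} and the choice of $L$, we have $\dot y_L\geq v_*-C\eta$ on all of $[t_2,T]$. Integrating from $t_1$ to $T$, we obtain
\[
\dot y_L(T)\geq v_*-C\eta,\qquad y_L(T)\geq(v_*-C\eta)T.
\]

\smallskip
\emph{Step 3. Conclusion.}
At time $T$, the definition of $y_L$ and \eqref{eq:slope} now give
\[
\dot I_L=\frac2F\big(y_L\dot y_L-F^2T\big)\geq(2FM-C\eta)T,\qquad M-\mu_L\leq C\eta.
\]
Since $(1-\Psi_L)^2\leq1-\Psi_L^2$, we have $|\dot X-\dot I_L|\leq2\sqrt{K(M-\mu_L)}\leq C\sqrt\eta\,T$. Together with \eqref{eq:upper}, this yields
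\[
K(T)-FT\dot X(T)+F^2MT^2\leq C\sqrt\eta\,T^2
\]
for all large $T$. As $\eta$ is arbitrary, \eqref{eq:fall} follows from \eqref{eq:reduction}. The last assertion of the theorem follows from Chebyshev's inequality.
\end{proof}

\section{Repulsive interactions}\label{sec:rate}

When $g=0$ and $\rho_2\geq0$, identity \eqref{eq:virial} gives $\ddot I\geq\mc Q_\Phi(u)$ for every convex $\Phi$. No averaging is then needed, and Theorem~\ref{thm:rate} reduces to an inequality for a one-body quadratic form.

\subsection{A convex weight}
In this subsection, constants depend only on $F$ and $V$.

\begin{proposition}\label{prop:weight}
There are $\gamma\in(0,1)$ and a smooth convex function $\Phi$ on $\R^3$, with bounded derivatives of orders $1$ to $4$, such that $\Phi\geq x_1$, $|\nabla\Phi|^2\leq\partial_1\Phi$, and
\begin{align}\label{eq:key}
\mc Q_\Phi(u)\geq\int\Big(2F(1-\gamma)|\nabla\Phi|^2+2F\gamma+\gamma w\Big)|u|^2
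\end{align}
for all $t\geq0$ and all $u\in H^1(\R^3)$.
\end{proposition}

\begin{proof}
We write $\rho=|u|^2$. The parameters $b\geq2A$, $k\geq1$, $R\geq3b$ and $\veps\in(0,1/2]$ will be fixed in this order.

\smallskip
\emph{Step 1. Definition of a first weight.}
Let $r=(b^2+|x|^2)^{1/2}$, $\varphi=(3x_1+r)/4$ and $H=\nabla^2\varphi$. Direct computations give $x_1\leq\varphi\leq r$, $\frac12\leq|\nabla\varphi|\leq1$, and
\begin{align}\label{eq:varphi}
\partial_1\varphi-|\nabla\varphi|^2\geq\frac{b^2}{16r^2},\qquad\frac{b^2}{4r^3}\leq H\leq\frac1{4r},\qquad\Delta^2\varphi=-\frac{15b^4}{4r^7}.
\end{align}

Let $\kappa:\R\to[-k,k]$ be smooth, equal to $k$ on $(-\infty,R]$ and to $-k$ on $[2R,\infty)$, with $|\kappa'|\leq Ck/R$. Let $a>0$ solve $a'=\kappa a$ with $\int_\R a=1$. Define
\[
\psi(\xi)=\int_{-\infty}^\xi a,\qquad\Theta(\xi)=\xi+\int_\xi^\infty(1-\psi),\qquad\Phi_0=\Theta(\varphi).
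\]
Then $\Theta'=\psi$ and $\Theta''=a$, so $\Phi_0$ is convex and $\Phi_0\geq x_1$. Integrating $|a'|\leq ka$ from either end of the line gives
\begin{align}\label{eq:a}
a\leq k\min(\psi,1-\psi)\leq2k\psi(1-\psi).
\end{align}
Also $a=k\psi$ on $(-\infty,R]$. From now on, $\psi$, $a$ and $\kappa$ are evaluated at $\varphi(x)$. By \eqref{eq:varphi},
\begin{align}\label{eq:S}
S:=2F\big(\partial_1\Phi_0-|\nabla\Phi_0|^2\big)\geq\frac{Fb^2}{8r^2}\,\psi+\frac F2\,\psi(1-\psi).
\end{align}

\smallskip
\emph{Step 2. The kinetic terms.}
Put $v=\sqrt\psi\,u$ and $\beta=\frac12(\kappa|\nabla\varphi|^2+\Delta\varphi)$. By Lemma~\ref{lem:app},
\begin{align}\label{eq:squares}
\int4\nabla^2\Phi_0(\nabla u,\nabla\overline u)-\Delta^2\Phi_0\,\rho=\int4a|\nabla\varphi\cdot\nabla u+\beta u|^2+4H(\nabla v,\nabla\overline v)+q\rho,
\end{align}
where
\begin{align}\label{eq:q}
q=a\kappa'|\nabla\varphi|^4+a\Big(2\kappa-\frac a\psi\Big)H(\nabla\varphi,\nabla\varphi)-\psi\Delta^2\varphi.
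\end{align}
On $\{\varphi\leq R\}$ we have $\kappa=a/\psi=k$, and so $q\geq0$. On $\{\varphi\geq R\}$ we have $r\geq R$, and \eqref{eq:varphi} and \eqref{eq:a} give $q\geq-Ck^2R^{-1}\psi(1-\psi)$. Hence $q\geq-S/4$ everywhere, provided $R$ is large in terms of $k$.

\smallskip
\emph{Step 3. The potential.}
Write $V=V_1+V_2$ with $V_1=\chi(x/b)V$, where $0\leq\chi\leq1$ is a smooth cutoff equal to $1$ on $\{|x|\leq1\}$ and supported in $\{|x|\leq2\}$. By \eqref{eq:w}, $|\nabla V_2|\leq C/r^2$ with $C$ independent of $b$. By \eqref{eq:S}, we can fix $b$ so that $2\psi|\nabla V_2|\leq S/4$.

On the ball $B=\{|x|\leq2b\}$ we have $\varphi\leq R$. There, the first square in \eqref{eq:squares} equals $4k|\nabla\varphi\cdot\nabla v+\frac12\Delta\varphi\,v|^2$. An integration by parts gives
\begin{align*}
-2\int\nabla\Phi_0\cdot\nabla V_1\,\rho&=4\re\int_BV_1\overline v\,\big(\nabla\varphi\cdot\nabla v+\tfrac12\Delta\varphi\,v\big)\\
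&\geq-4k\int_B\big|\nabla\varphi\cdot\nabla v+\tfrac12\Delta\varphi\,v\big|^2-\frac1k\int w|v|^2.
\end{align*}
Collecting terms, we obtain
\[
\mc Q_{\Phi_0}(u)-2F\int|\nabla\Phi_0|^2\rho\geq\int4H(\nabla v,\nabla\overline v)+\frac12S\rho-\frac1kw|v|^2.
\]

Hardy's inequality gives $\int_Bw|v|^2\leq C\norm v_{H^1(B)}^2$, while $w\leq C/r^2$ outside $B$. By \eqref{eq:varphi} and \eqref{eq:S}, there is thus $c_1\in(0,1)$, independent of $k$, $R$ and $t$, such that
\[
\int4H(\nabla v,\nabla\overline v)+\frac14S\rho\geq c_1\int w|v|^2.
\]
We fix $k=2/c_1$, and then $R$ as in Step 2. This gives
\begin{align}\label{eq:Q0}
\mc Q_{\Phi_0}(u)-2F\int|\nabla\Phi_0|^2\rho\geq\int\Big(\frac S4+\frac{c_1}2w\psi\Big)\rho.
\end{align}

\smallskip
\emph{Step 4. The upstream region.}
Let $\Phi=(1-\veps)\Phi_0+\veps x_1$. It is convex and $\Phi\geq x_1$. The set $\{p\in\R^3:|p|^2\leq p_1\}$ is a ball containing both $\nabla\Phi_0$ and $e_1$, so $|\nabla\Phi|^2\leq\partial_1\Phi$. Put $d=|\nabla\Phi_0-e_1|^2$. We have
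\[
|\nabla\Phi|^2=(1-\veps)|\nabla\Phi_0|^2+\veps-\veps(1-\veps)d,\qquad\mc Q_{x_1}(u)\geq\int(2F-2w)\rho.
\]
Since $\mc Q_\Phi$ is linear in $\Phi$, \eqref{eq:Q0} implies
\[
\mc Q_\Phi(u)-2F\int|\nabla\Phi|^2\rho\geq\int\Big(\frac S8+\frac{c_1}4w\psi+\veps Fd-2\veps w\Big)\rho.
\]

We claim that $3\veps w\leq\frac{c_1}4w\psi+\frac{\veps F}2d$ for small $\veps$. Choose $L$ such that $w\leq F/24$ for $|x|\geq L$. If $|x|\geq L$ and $\psi\leq1/2$, then $d\geq1/4$ and the claim holds. At all other points $\psi$ is bounded below by a positive constant, and the claim holds for small $\veps$.

Finally, we use
\[
\frac S{2F}+d=1-\partial_1\Phi_0\geq1-\partial_1\Phi\geq\frac12\big(1-|\nabla\Phi|^2\big)
\]
to conclude that
\[
\mc Q_\Phi(u)-2F\int|\nabla\Phi|^2\rho\geq\int\Big(\frac{\veps F}4\big(1-|\nabla\Phi|^2\big)+\veps w\Big)\rho.
\]
This implies \eqref{eq:key} with $\gamma=\veps/8$.
\end{proof}

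\subsection{The differential inequality}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $\Phi$ and $\gamma$ be given by Proposition~\ref{prop:weight}. Inequality \eqref{eq:key} extends to Hilbert-space-valued functions by summing over a basis. Put $I=\int\Phi\rho$ and $\mu=\int|\nabla\Phi|^2\rho\leq M$. Since $\Phi$ is convex and $\rho_2\geq0$, Lemma~\ref{lem:virial} gives
\begin{align}\label{eq:ODE}
|\dot I|\leq2\sqrt{\mu K},\qquad\ddot I\geq2F\big((1-\gamma)\mu+\gamma M\big)+\gamma\int w\rho.
\end{align}
From now on, constants may depend on the solution.

\smallskip
\emph{Step 1. The energy.}
By \eqref{eq:ODE}, $\dot E\leq\int w\rho\leq\ddot I/\gamma$. Hence $E\leq C(1+\sqrt K)$. The interaction energy is nonnegative, $X\leq I$, and $|\int V\rho|\leq C\sqrt K$ by Hardy's inequality. So $K\leq FI+C(1+\sqrt K)$. Completing the square, we find a constant $C_1$ such that
\[
y:=(FI+C_1)^{1/2}\geq1,\qquad\sqrt K\leq y+C.
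\]
Put $c_*=F\sqrt M$. Since $2y\dot y=F\dot I$, \eqref{eq:ODE} yields
\begin{align}\label{eq:y}
\dot y^2\leq F^2\mu+\frac Cy,\qquad y\ddot y=\frac F2\ddot I-\dot y^2\geq\gamma\big(c_*^2-\dot y^2\big)-\frac Cy.
\end{align}

\smallskip
\emph{Step 2. Convergence of the slope.}
Because $\ddot I\geq2F\gamma M$, we have $\dot y>0$ and $y\geq t/C$ for large $t$. Let $z=c_*-\dot y$. The first inequality in \eqref{eq:y} gives $z\geq-C/t$, and hence $y\leq2c_*t$ for large $t$. The second inequality then gives
\[
\dot z\leq-\gamma\,\frac{c_*+\dot y}y\,z+\frac C{t^2}\leq-\frac\gamma{2t}\,z+\frac{C'}{t^2}.
\]
When $z<0$, the last step uses $|z|\leq C/t$. Integrating, we get $|z|\leq Ct^{-\gamma/2}$, and so $y=c_*t+O(t^{1-\gamma/2})$.

\smallskip
\emph{Step 3. Conclusion.}
Steps 1 and 2 give
\[
K\leq F^2Mt^2+Ct^{2-\gamma/2},\qquad\dot I=2FMt+O(t^{1-\gamma/2}),\qquad M-\mu\leq Ct^{-\gamma/2}.
\]
The bound $|\nabla\Phi|^2\leq\partial_1\Phi$ implies $|\nabla\Phi-e_1|^2\leq1-|\nabla\Phi|^2$. Hence
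\[
|\dot X-\dot I|\leq2\sqrt{K(M-\mu)}\leq Ct^{1-\gamma/4}.
\]
It follows that $K-Ft\dot X+F^2Mt^2\leq Ct^{2-\gamma/4}$. By \eqref{eq:reduction} and Chebyshev's inequality, the theorem holds with $\delta_0=\gamma/8$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AC}]
We use the classical Kramers--Henneberger change of frame. For \eqref{eq:MF}, write
\[
u(t,x)=e^{i(\dot c(t)\cdot x/2+\vartheta(t))}\,\widetilde u(t,x-c(t)),\qquad\dot\vartheta=F\,c\cdot e_1-\tfrac14|\dot c|^2.
\]
For \eqref{eq:MB}, make the same substitution in each variable. The new unknown is a solution of the equation with the constant force $Fe_1$ and the potential $V(t,x+c(t))$. This potential satisfies Assumption~\ref{assumV} with a larger $A$. Since $c$ and $\dot c$ are bounded, the substitution changes the two norms in \eqref{eq:fall} by $O(1)$. This proves the first assertion, with $\delta_0$ now depending also on $c$. The second assertion follows because a continuous periodic function with zero mean has a periodic second primitive.
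\end{proof}

\appendix

\section{Completing the squares}\label{app}

\begin{lemma}\label{lem:app}
In the notation of the proof of Proposition~\ref{prop:weight}, identity \eqref{eq:squares} holds with $q$ given by \eqref{eq:q}.
\end{lemma}

\begin{proof}
Write $D=\nabla\varphi\cdot\nabla$, $s=|\nabla\varphi|^2$, $\ell=\Delta\varphi$ and $h=H(\nabla\varphi,\nabla\varphi)$. Then
\[
\nabla s=2H\nabla\varphi,\qquad Ds=2h,\qquad\dv(a\nabla\varphi)=2a\beta,\qquad\nabla^2\Phi_0=a\,\nabla\varphi\otimes\nabla\varphi+\psi H.
\]
Also $\nabla v=\sqrt\psi\,(\nabla u+\frac a{2\psi}u\nabla\varphi)$. Expanding the squares and integrating by parts, we get
\begin{align*}
\int4a|Du|^2&=\int4a|Du+\beta u|^2+p_1\rho,\\
\int4\psi H(\nabla u,\nabla\overline u)&=\int4H(\nabla v,\nabla\overline v)+p_2\rho,
\end{align*}
where
\begin{align*}
p_1&=4a\beta^2+4aD\beta=a(\kappa s+\ell)^2+2a\big(\kappa's^2+2\kappa h+D\ell\big),\\
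p_2&=\dv(a\nabla s)-\frac{a^2}\psi h=a\Delta s+2a\kappa h-\frac{a^2}\psi h.
\end{align*}
On the other hand, $\Delta\Phi_0=as+\psi\ell$, and therefore
\[
\Delta^2\Phi_0=a(\kappa s+\ell)^2+a\kappa's^2+4a\kappa h+a\Delta s+2aD\ell+\psi\Delta^2\varphi.
\]
Thus
\[
p_1+p_2-\Delta^2\Phi_0=a\kappa's^2+a\Big(2\kappa-\frac a\psi\Big)h-\psi\Delta^2\varphi=q.\qedhere
\]
\end{proof}

\begin{thebibliography}{EKPV08}

\bibitem[Ada07]{Ada07}
T.~Adachi, Asymptotic completeness for $N$-body quantum systems with long-range interactions in a time-periodic electric field, \emph{Comm. Math. Phys.} 275 (2007), 443--477.

\bibitem[AKS10]{AKS10}
T.~Adachi, T.~Kimura and Y.~Shimizu, Scattering theory for two-body quantum systems with singular potentials in a time-periodic electric field, \emph{J. Math. Phys.} 51 (2010), 032103.

\bibitem[AH77]{AH77}
J.~E. Avron and I.~W. Herbst, Spectral and scattering theory of Schr\"odinger operators related to the Stark effect, \emph{Comm. Math. Phys.} 52 (1977), 239--254.

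\bibitem[CL99]{CL99}
E.~Canc\`es and C.~Le Bris, On the time-dependent Hartree--Fock equations coupled with a classical nuclear dynamics, \emph{Math. Models Methods Appl. Sci.} 9 (1999), 963--990.

\bibitem[CN04]{CN04}
R.~Carles and Y.~Nakamura, Nonlinear Schr\"odinger equations with Stark potential, \emph{Hokkaido Math. J.} 33 (2004), 719--729.

\bibitem[CLT10]{CLT10}
O.~Costin, J.~L. Lebowitz and S.~Tanveer, Ionization of Coulomb systems in $\R^3$ by time periodic forcings of arbitrary size, \emph{Comm. Math. Phys.} 296 (2010), 681--738.

\bibitem[EKPV08]{EKPV08}
L.~Escauriaza, C.~E. Kenig, G.~Ponce and L.~Vega, Hardy's uncertainty principle, convexity and Schr\"odinger evolutions, \emph{J. Eur. Math. Soc.} 10 (2008), 883--907.

\bibitem[FH82]{FH82}
R.~Froese and I.~Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, \emph{Comm. Math. Phys.} 87 (1982), 429--447.

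\bibitem[HMS95]{HMS95}
I.~Herbst, J.~S. M\o ller and E.~Skibsted, Spectral analysis of $N$-body Stark Hamiltonians, \emph{Comm. Math. Phys.} 174 (1995), 261--294.

\bibitem[HMS96]{HMS96}
I.~Herbst, J.~S. M\o ller and E.~Skibsted, Asymptotic completeness for $N$-body Stark Hamiltonians, \emph{Comm. Math. Phys.} 174 (1996), 509--535.

\bibitem[Kat87]{Kat87}
T.~Kato, On nonlinear Schr\"odinger equations, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 46 (1987), 113--129.

\bibitem[KT98]{KT98}
M.~Keel and T.~Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998), 955--980.

\bibitem[LL13]{LL13}
E.~Lenzmann and M.~Lewin, Dynamical ionization bounds for atoms, \emph{Anal. PDE} 6 (2013), 1183--1211.

\bibitem[Mol00]{Mol00}
J.~S. M\o ller, Two-body short-range systems in a time-periodic electric field, \emph{Duke Math. J.} 105 (2000), 135--166.

\bibitem[Opp28]{Opp28}
J.~R. Oppenheimer, Three notes on the quantum theory of aperiodic effects, \emph{Phys. Rev.} 31 (1928), 66--81.

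\bibitem[PS21]{PS21}
F.~Pusateri and I.~M. Sigal, Long-time behaviour of time-dependent density functional theory, \emph{Arch. Ration. Mech. Anal.} 241 (2021), 447--473.

\bibitem[Sig89]{Sig89}
I.~M. Sigal, Stark effect in multielectron systems: non-existence of bound states, \emph{Comm. Math. Phys.} 122 (1989), 1--22.

\bibitem[Yaj16]{Yaj16}
K.~Yajima, Existence and regularity of propagators for multi-particle Schr\"odinger equations in external fields, \emph{Comm. Math. Phys.} 347 (2016), 103--126.

\end{thebibliography}

\end{document}
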